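# Subpolynomial approximation for the discrete time–cost tradeoff problem and length-bounded cuts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of deleting a minimum-weight set of difference constraints to make a system feasible. It contains the deadline version of the discrete time–cost tradeoff problem, DAG vertex deletion, and length-bounded cut. For instances with $N$ variables and constraints, we give an $O(N^\gamma)$-approximation in expected polynomial time for every fixed $\gamma>0$. We also give a $2^{O(\sqrt{\log N\log\log N})}$-approximation in expected quasi-polynomial time. The numbers in the input are arbitrary, and deadlines and length bounds are met exactly. The previous ratios were linear for the first two problems, and $O(n^{2/3})$ and $O(\sqrt n)$ for length-bounded edge and vertex cuts.

We also settle the bounded-depth question of Daboul, Held and Vygen. For every fixed depth $d$, their ratio $d/2$ is optimal under the Unique Games Conjecture.

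## 1. Introduction

In the **discrete time–cost tradeoff problem** (TCT), we are given partially ordered jobs, a finite list of duration/cost pairs for each job, and a deadline. We must choose one pair per job so that every chain meets the deadline, at minimum total cost. The *depth* $d$ is the number of jobs in a longest chain.

**DAG vertex deletion** (DVD) asks for a cheapest vertex set meeting all $h$-vertex paths of an acyclic digraph. **Length-bounded cut** asks for a cheapest set of edges, or of vertices, meeting all $s$–$t$ paths of length at most $h$. In both problems $h$ is part of the input.

All three are special cases of the following problem.

> **Difference constraint deletion (DCD).** We are given a set $V$ of $n$ variables and a set $E$ of constraints $x_a-x_b\le c$, with $c$ rational. Each constraint $e$ has a weight $w_e\in\mathbb Q_{>0}\cup\{\infty\}$. Find $x\in\mathbb R^V$ minimizing the total weight of violated constraints.

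Equivalently, one must delete arcs of minimum weight to destroy all negative cycles of a digraph. Constraints of infinite weight are called *hard*, and we assume that they are jointly satisfiable. We write $N=|V|+|E|$.

### Previous results

For TCT, Daboul, Held and Vygen [DHV] gave a $d/2$-approximation. Skutella [Sku] gave an $l$-approximation for durations in $\{0,\dots,l\}$. He also gave an algorithm that exceeds the optimal cost by a factor $1/(1-\mu)$ and the deadline by a factor $1/\mu$, for any $0<\mu<1$. DVD has a simple $h$-approximation.

With an exact deadline, these ratios can be linear in the number of jobs. So can the integrality gap of the natural LP [DHV, Figure 1]. I know of no earlier ratio $O(n^{1-c})$, with $c>0$, for either problem.

For length-bounded cut with unit lengths and weights, Baier et al. [B+] obtained ratios $O(n^{2/3})$ for edges and $O(\sqrt n)$ for vertices, with matching LP gaps. Chlamtáč and Kolman [CK] improved the ratio for vertex cuts when $h$ is fixed. For general DCD, parameterized algorithms and hardness results appear in [BGMM].

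Under the Unique Games Conjecture (UGC), none of these problems has a constant-factor approximation [Sve, Lee]. For TCT of fixed depth $d$, [DHV] proved hardness below $(d+2)/4$ and left the gap to $d/2$ open.

### New results

**Theorem 1.** For every integer $k\ge1$ there is a randomized algorithm for DCD that always returns a solution of cost at most
$$N^{6/k}(\log N)^{O(k)}\cdot \mathrm{OPT}.$$
Its expected running time is $N^{O(k)}$ times a polynomial in the input length. The implied constants are absolute.

Taking $k$ constant, or $k\approx\sqrt{\log N/\log\log N}$, gives the following.

**Corollary 2.** TCT, DVD, and length-bounded cut admit

* an $O(n^\gamma)$-approximation in expected polynomial time, for every fixed $\gamma>0$;
* a $2^{O(\sqrt{\log n\log\log n})}$-approximation in expected quasi-polynomial time.

Here $n$ is the number of duration/cost pairs for TCT, and the number of vertices of the simple input graph otherwise. For length-bounded cut, this covers edge and vertex cuts, directed and undirected graphs, and arbitrary nonnegative weights and lengths.

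Deletion of general linear inequalities [ABSS, AK] and directed multicut [ChK] are hard to approximate within $2^{\log^{1-\epsilon}n}$ for every $\epsilon>0$. By Corollary 2, our problems have no such hardness unless NP has randomized quasi-polynomial algorithms.

**Theorem 3.** Assume the UGC. For every fixed $d\ge2$ and $\epsilon>0$, it is NP-hard to approximate TCT of depth $d$ within $d/2-\epsilon$.

A proof of the UGC was announced in [OAI]. Given that result, Theorem 3 is unconditional. Theorem 1 does not depend on it.

### Ideas and credits

We round a Sherali–Adams solution [SA]. Its mean vector satisfies the hard constraints but may violate every other constraint by a small amount. The task is to concentrate this violation on few constraints.

Fix a variable $u$, shift the solution so that $x_u=0$, and take minima and maxima of independent copies. For a parameter $K$, this expresses the mean, minus a penalty that vanishes at $u$, as an average of $O(\log K)$ other means. For constraints where the penalty is small, each piece either has weight $1/K$ or can be treated at a scale $K$ times finer.

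We round the pieces recursively, average them by a monotone rounding rule, and take a randomly shifted maximum over $u$. Each level loses a factor $O(\log^2K)$. A factor $K^3$ is lost only once. A separate scaling argument then removes all dependence on the size of the numbers.

The min/max step resembles Arıkan's polarization of the erasure channel [Arı]. The random shifts follow Miller, Peng and Xu [MPX]. Section 4 uses region growing [LR, ENSS], round-or-cut [CFLP], and shortest-path scaling [Gol], which was combined with low-diameter decompositions in [BNW]. Theorem 3 applies the dictatorship-test method of Svensson [Sve] and Lee [Lee] to a modification of the gap instance in [DHV].

## 2. Preliminaries

Logarithms are to base 2. By scaling, we assume that right-hand sides and finite weights are integers. We write $e=(a,b,c)$ for the constraint $x_a-x_b\le c$, where $a\ne b$. Its *violation* is
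$$\Delta_e(x)=\max\{0,\ x_a-x_b-c\}.$$
Adding a constant to all coordinates does not change $\Delta_e$. If several vectors satisfy $e$, so do their coordinatewise minimum, maximum and median.

We also view $e$ as an arc from $a$ to $b$ of *cost* $c$. A system is feasible exactly when it has no cycle of negative cost. In that case a solution is obtained by letting $x_a$ be the minimum cost of a possibly empty path starting at $a$. A *deletion set* is a set of arcs meeting every negative cycle.

**Proof of Corollary 2 from Theorem 1.** For TCT, introduce an origin $o$ and start and finish variables $s_v,f_v$ for each job $v$. After removing dominated pairs, let $v$ have durations $t_1<\dots<t_r$ and costs $c_1>\dots>c_r$. With deadline $T$, impose the hard constraints
$$s_v\ge o,\qquad f_v\le o+T,\qquad f_v-s_v\ge t_1,\qquad f_v\le s_{v'}\quad(v\prec v').$$
For $i<r$, add the constraint $f_v-s_v\ge t_{i+1}$ with weight $c_i-c_{i+1}$. If $t_j$ is the longest duration that fits in $[s_v,f_v]$, the violated weight at $v$ is $c_j-c_r$. The TCT objective is therefore the DCD objective plus a nonnegative constant, so approximation ratios carry over.

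DVD is TCT with pairs $(1,0)$ and $(0,w_v)$ and deadline $h-1$.

For length-bounded cut, scale the lengths and $h$ to integers. Impose the hard constraint $x_t-x_s\ge h+1$. For each arc $uv$, add $x_v-x_u\le\operatorname{len}(uv)$ with the weight of that arc. An undirected edge gives two such constraints, of which at most one can be violated. The violated edges of any finite-cost solution form a length-bounded cut. Conversely, after removing a cut, the vector $x_v=\min\{\operatorname{dist}(s,v),h+1\}$ satisfies all remaining constraints. For vertex cuts, split each nonterminal vertex into a deletable arc of length zero and make the original arcs hard.

In each case $N=O(n^2)$. ∎

### Local distributions

An *$h$-local distribution* $X$ assigns to every set $I\subseteq V$ with $|I|\le h$ a finitely supported distribution on $\mathbb Z^I$, with consistent marginals. We use probability notation for expressions involving at most $h$ coordinates. For $h\ge2$, put
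$$m_v(X)=\mathbb E X_v,\qquad \varepsilon_e(X)=\Pr[\Delta_e(X)>0],\qquad \lambda_e(X)=\mathbb E\,\Delta_e(X).$$
By convexity, $\Delta_e(m(X))\le\lambda_e(X)$.

We use three operations. *Pinning at $u$* produces $(X_v-X_u)_{v\in V}$, which is $(h-1)$-local. The coordinatewise maximum $X^\vee$ and minimum $X^\wedge$ of two independent copies of $X$ are $h$-local. These are defined separately on each set $I$, so no global distribution is needed.

Since $\max(s,t)+\min(s,t)=s+t$,
$$m(X)=\tfrac12m(X^\vee)+\tfrac12m(X^\wedge).\tag{1}$$
Pinning preserves $\varepsilon_e$ and $\lambda_e$. Each of $\vee$ and $\wedge$ at most doubles them, because the violation of a maximum or minimum of two vectors is at most the larger of their violations.

## 3. Rounding local distributions

**Theorem 4.** Let $k,L,M$ be positive integers with $M\ge\max\{n,2L,4\}$. There is an integer $\alpha=\alpha(n,M,k)\le M^{3/k}(\log M)^{O(k)}$ with the following property. Given a $(2k+2)$-local distribution $X$ with values in $\{0,\dots,L\}$, one can sample $y\in\mathbb Z^V$ such that every constraint $e=(a,b,c)$ with integer $|c|\le L$ satisfies
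$$\Pr[y\text{ violates }e]\le\alpha\,\frac{\lceil M\varepsilon_e(X)\rceil}{M}.$$
The expected time is $M^{O(k)}$ times a polynomial in the encoding length of $X$.

In particular, constraints with $\varepsilon_e(X)=0$ are never violated.

Throughout this section, let
$$\Lambda=\lceil2\log n\rceil+2.$$
Let $K=2^S$ be the least power of two with $K\ge\max\{M^{1/k},3\Lambda\}$, and let $B=2S$.

### 3.1 Splitting

Consider words over $\{\vee,\wedge\}$. Starting from the empty word, extend a word in both ways until it contains both letters or has length $S$. This gives a binary tree with $B$ leaves:

* the *mixed* words $\vee^j\wedge$ and $\wedge^j\vee$, for $1\le j<S$;
* the two *pure* words $\vee^S$ and $\wedge^S$.

Give a leaf $\omega$ the weight $p_\omega=2^{-|\omega|}$. The weights sum to one and are all at least $1/K$. The pure words have weight exactly $1/K$.

Let $X$ be $h$-local with $h\ge3$, and let $u\in V$. Let $P$ be $X$ pinned at $u$, and put $Q=P^\wedge$. Define
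$$\rho_u(v)=m_v(P)-m_v(Q).$$
Then $\rho_u\ge0$ and $\rho_u(u)=0$. Let $X^{u,\omega}$ be the $(h-1)$-local distribution obtained from $Q$ by applying the letters of $\omega$ from left to right.

**Lemma 5.** We have
$$\sum_\omega p_\omega\, m(X^{u,\omega})=m(X)-m_u(X)\mathbf 1-\rho_u.\tag{2}$$
Let $e=(a,b,c)$ with $c$ an integer, and write $\varepsilon=\varepsilon_e(X)$ and $\lambda=\lambda_e(X)$. Every leaf $\omega$ satisfies
$$p_\omega\varepsilon_e(X^{u,\omega})\le2\varepsilon,\qquad p_\omega\lambda_e(X^{u,\omega})\le2\lambda.\tag{3}$$
Every mixed leaf also satisfies
$$p_\omega\lambda_e(X^{u,\omega})\le2K\varepsilon\,\bigl(\rho_u(a)+\lambda\bigr).\tag{4}$$

**Proof.** Applying (1) at each internal node of the tree shows that the left side of (2) equals $m(Q)$. This gives (2). The distribution $X^{u,\omega}$ arises from $P$ by $|\omega|+1$ operations, each of which at most doubles $\varepsilon_e$ and $\lambda_e$. This gives (3).

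For (4), put $R=\min\{Q_a,Q_b+c\}$, so that $\Delta_e(Q)=Q_a-R$. For $t\in\mathbb Z$, let $s_t=\Pr[Q_a\ge t]$ and $s'_t=\Pr[R\ge t]$. Then
$$0\le s_t-s'_t\le2\varepsilon,\qquad \sum_t(s_t-s'_t)\le2\lambda.\tag{5}$$
With $r_t=\Pr[P_a\ge t]$, we have $s_t=r_t^2$ and $\rho_u(a)=\sum_t r_t(1-r_t)$. Hence
$$\sum_t s_t(1-s_t)\le2\rho_u(a).\tag{6}$$

The word $\omega$ describes a min/max formula $F$ on $2^{|\omega|}$ independent copies. Write $F(Q_a)$ for its value on the copies of $Q_a$, and likewise for $Q_b$ and $R$. Monotonicity gives $F(R)\le\min\{F(Q_a),F(Q_b)+c\}$. Therefore
$$\lambda_e(X^{u,\omega})\le\mathbb E\,[F(Q_a)-F(R)]=\sum_t\bigl(g(s_t)-g(s'_t)\bigr),$$
where $g(\theta)$ is the probability that $F=1$ on independent Bernoulli$(\theta)$ inputs.

For $\omega=\vee^j\wedge$, put $J=2^j$, so that $2\le J\le K/2$. Then $p_\omega=1/(2J)$ and $g(\theta)=(1-(1-\theta)^J)^2$. Consequently
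$$p_\omega g'(\theta)=\bigl(1-(1-\theta)^J\bigr)(1-\theta)^{J-1}\le\tfrac K2\,\theta(1-\theta).$$
For $\wedge^j\vee$, the function is $1-g(1-\theta)$, so the same bound holds.

For $\theta\in[s'_t,s_t]$ we have $\theta(1-\theta)\le s_t(1-s_t)+(s_t-s'_t)$. By (5) and (6),
$$p_\omega\lambda_e(X^{u,\omega})\le\frac K2\sum_t(s_t-s'_t)\bigl(s_t(1-s_t)+s_t-s'_t\bigr)\le\frac K2\cdot2\varepsilon\,\bigl(2\rho_u(a)+2\lambda\bigr).\qquad∎$$

### 3.2 Averaging and gluing

For a scale $\delta>0$, define the loss
$$\phi_{e,\delta}(y)=\mathbf 1[\Delta_e(y)>0]+\Delta_e(y)/\delta.$$
An ordinary average can violate a constraint even if only one input of tiny weight does. The next lemma gives an approximate average that charges each input in proportion to its weight.

**Lemma 6.** Let $y^1,\dots,y^B\in\mathbb R^V$, let $p_1,\dots,p_B\ge1/K$ sum to one, and put $\bar y=\sum_ip_iy^i$. For any $\delta>0$, one can sample $z$ such that $\|z-\bar y\|_\infty\le\delta$ always, and for every constraint $e$,
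$$\mathbb E\,\phi_{e,\delta}(z)\le10B\sum_ip_i\,\phi_{e,\delta}(y^i).$$

**Proof.** Choose $U_1,\dots,U_B$ independently and uniformly from $\{0,1/K,\dots,(K-1)/K\}$. Set
$$z_v=\max\Bigl\{t\in\mathbb R:\ \sum_i\bigl\lfloor Bp_i(y^i_v-t)/\delta+U_i\bigr\rfloor\ge0\Bigr\}.$$
The sum is nonincreasing and left-continuous in $t$. It is nonnegative at $\bar y_v-\delta$ and negative at $\bar y_v+\delta$. So the maximum exists and lies in this interval. It can be computed by checking the $O(B)$ breakpoints there.

Let $e=(a,b,c)$ and $\Delta_i=\Delta_e(y^i)$, and suppose that $z$ violates $e$. The sum for $a$ is nonnegative at $t=z_a$. The sum for $b$ is negative at $t=z_a-c$, because $z_a-c>z_b$. Thus, for some $i$,
$$\bigl\lfloor Bp_i(y^i_a-z_a)/\delta+U_i\bigr\rfloor>\bigl\lfloor Bp_i(y^i_b+c-z_a)/\delta+U_i\bigr\rfloor.$$
This forces $\Delta_i>0$. Since $|z_a-\bar y_a|\le\delta$, it also forces the interval
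$$U_i+\frac{Bp_i}{\delta}\,\bigl[\,y^i_a-\bar y_a-\Delta_i-\delta,\ \ y^i_a-\bar y_a+\delta\,\bigr]$$
to contain an integer. This is a fixed interval translated by $U_i$. For $\Delta_i>0$, it contains an integer with probability at most
$$Bp_i(\Delta_i/\delta+2)+1/K\le3Bp_i\,\phi_{e,\delta}(y^i).$$
Hence $\Pr[\Delta_e(z)>0]\le3B\sum_ip_i\phi_{e,\delta}(y^i)$.

Finally, $\Delta_e(z)\le\sum_ip_i\Delta_i+2\delta$. It follows that
$$\phi_{e,\delta}(z)\le3\cdot\mathbf 1[\Delta_e(z)>0]+\sum_ip_i\Delta_i/\delta.$$
Taking expectations proves the bound with constant $9B+1\le10B$. ∎

For each $u\in V$, let $G_u$ be an independent geometric variable with $\Pr[G_u\ge j]=2^{-j}$ for $j=0,1,\dots$. Put $\xi_u=\min\{G_u,\Lambda-2\}$.

**Lemma 7.** For any real numbers $(r_u)_{u\in V}$, the expected number of $u$ with
$$\xi_u-r_u\ge\max_v(\xi_v-r_v)-4$$
is at most $33$.

**Proof.** First use $G$ in place of $\xi$. Fix all $G_v$ with $v\ne u$, and let $\theta=r_u+\max_{v\ne u}(G_v-r_v)$. Then
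$$\Pr[G_u\ge\theta-4]\le32\Pr[G_u\ge\theta+1].$$
The event on the right makes $u$ the unique maximizer. Summing over $u$ bounds the expected count by $32$.

The probability that $\xi\ne G$ is at most $n2^{-(\Lambda-2)}\le1/n$. Truncation therefore adds at most one to the expectation. ∎

### 3.3 The algorithm

The procedure $\operatorname{Round}(X,i,j)$ takes integers $i,j\ge0$ and an $(i+j+2)$-local distribution $X$. Its scale is $\delta=K^i$.

1. If $i=0$ or $j=0$, choose one uniform $U\in[0,1)$ and return the vector $(\lfloor m_v(X)+U\rfloor)_{v\in V}$.
2. Otherwise, for every $u\in V$ and every leaf $\omega$, compute
$$y^{u,\omega}=\begin{cases}\operatorname{Round}(X^{u,\omega},i-1,j)&\text{if $\omega$ is mixed},\\ \operatorname{Round}(X^{u,\omega},i,j-1)&\text{if $\omega$ is pure}.\end{cases}$$
3. For each $u$, apply Lemma 6 to the vectors $y^{u,\omega}$, with weights $p_\omega$ and scale $\delta$. Add $m_u(X)\mathbf 1$ to the result and call it $z^u$.
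4. Draw $\xi$ as in Lemma 7. Return $y$, where $y_v=\max_u(z^u_v+\delta\xi_u)$.

All random choices are independent.

**Lemma 8.** The output always satisfies $\|y-m(X)\|_\infty\le\Lambda\delta$. In step 3,
$$\|z^u-(m(X)-\rho_u)\|_\infty\le2\delta.\tag{7}$$

**Proof.** Induct on $i+j$. In step 1 the error is at most one.

Otherwise, mixed children have error at most $\Lambda\delta/K$. Pure children have error at most $\Lambda\delta$ and total weight $2/K$. The weighted error is therefore at most $3\Lambda\delta/K\le\delta$. Together with (2) and Lemma 6, this gives (7).

Since $\rho_u\ge0$ and $\xi_u\le\Lambda-2$, we get $y_v\le m_v(X)+\Lambda\delta$. Since $\rho_v(v)=0$, we also get $y_v\ge z^v_v\ge m_v(X)-2\delta$. ∎

Fix a constraint $e=(a,b,c)$ with $c$ an integer. Put $A=1320B^2$ and
$$\Phi(X,i,j)=K^{-i}\lambda_e(X)+K^3\varepsilon_e(X)+K^{-j}\,\mathbf 1[\varepsilon_e(X)>0].$$

**Lemma 9.** The output $y$ of $\operatorname{Round}(X,i,j)$ satisfies
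$$\mathbb E\,\phi_{e,\delta}(y)\le4A^{i+j}\,\Phi(X,i,j).$$

**Proof.** Induct on $i+j$. Write $\varepsilon,\lambda,\Phi$ for the values at $(X,i,j)$.

*Base cases.* In step 1, the difference $y_a-y_b$ is the floor or ceiling of $m_a(X)-m_b(X)$, and has that number as its mean. Since $c$ is an integer,
$$\mathbb E\,\Delta_e(y)=\Delta_e(m(X))\le\lambda.$$
If $i=0$, integrality gives $\phi_{e,1}(y)\le2\Delta_e(y)$, so the expected loss is at most $2\Phi$. If $j=0$, the expected loss is at most $\mathbf 1[\varepsilon>0]+\lambda/\delta\le\Phi$.

*Large expected violation.* Suppose $\lambda\ge\Lambda\delta$. Lemma 8 gives $\Delta_e(y)\le\lambda+2\Lambda\delta\le3\lambda$. The loss is then at most $4\lambda/\delta\le4\Phi$.

*Main case.* Suppose $i,j\ge1$ and $\lambda<\Lambda\delta$. Call $u$ a *contender* if its score $\xi_u-\rho_u(a)/\delta$ is within $4$ of the maximum score.

By (7), any $u$ attaining the maximum that defines $y_a$ is a contender. For such a $u$ we have $y_a-y_b\le z^u_a-z^u_b$. Hence
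$$\phi_{e,\delta}(y)\le\sum_{u\text{ contender}}\phi_{e,\delta}(z^u).\tag{8}$$
The set of contenders depends only on $X$ and $\xi$, so it is independent of the vectors $z^u$. Its expected size is at most $33$ by Lemma 7.

The score of $a$ is nonnegative. So a vertex $u$ can be a contender only if $\rho_u(a)\le(\Lambda+2)\delta$. For any such $u$,
$$\rho_u(a)+\lambda\le(2\Lambda+2)\delta\le K\delta.$$
For mixed $\omega$, inequality (4) now gives
$$\frac{p_\omega\lambda_e(X^{u,\omega})}{\delta/K}\le2K^3\varepsilon.$$
Combining this with (3),
$$p_\omega\Phi(X^{u,\omega},i-1,j)\le4K^3\varepsilon+K^{-j}\mathbf 1[\varepsilon>0]\le4\Phi.$$
For pure $\omega$, (3) and $p_\omega=1/K$ give
$$p_\omega\Phi(X^{u,\omega},i,j-1)\le2\Phi.$$

Every child has scale at most $\delta$, and the loss is nonincreasing in the scale. Lemma 6 and the induction hypothesis therefore give, for every possible contender $u$,
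$$\mathbb E\,\phi_{e,\delta}(z^u)\le10B\cdot B\cdot4A^{i+j-1}\cdot4\Phi.$$
By (8), the expected loss of $y$ is at most $33$ times this quantity, which equals $4A^{i+j}\Phi$. ∎

**Proof of Theorem 4.** Run $\operatorname{Round}(X,k,k)$ and round every coordinate down. Rounding down preserves each satisfied constraint with an integer right-hand side.

We have $\lambda_e(X)\le2L\varepsilon_e(X)$ and $K^k\ge M\ge2L$. Therefore
$$\Phi(X,k,k)\le(K^3+1)\varepsilon_e(X)+\frac{\mathbf 1[\varepsilon_e(X)>0]}M\le(K^3+2)\frac{\lceil M\varepsilon_e(X)\rceil}M.$$
Lemma 9 proves the guarantee with $\alpha=4A^{2k}(K^3+2)\le M^{3/k}(\log M)^{O(k)}$.

The recursion has depth at most $2k$ and branching $nB$. All three operations preserve the inequalities $|X_v-X_{v'}|\le L$, so all values stay in $[-L,L]$. Each local distribution is thus a table with $M^{O(k)}$ entries, computable by enumeration.

Over a common denominator, a min or max operation at most doubles the bit length of the probabilities. The total growth is at most a factor $(2K)^{2k}=M^{O(k)}$. Each random step has polynomially many outcomes with rational probabilities, or is a product of such steps. It can therefore be sampled exactly in expected polynomial time. ∎

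## 4. Arbitrary right-hand sides

Theorem 4 is useful when the right-hand sides are polynomially bounded. For general inputs we apply it in a sequence of scaling phases. There may be many phases, so we arrange that rounding can delete any given arc in only $O(\log^2n)$ of them.

Set $L=26n^2$ and $M=52N^2$. Take $\alpha$ from Theorem 4, and put $r=1/(100\alpha)$.

Fix a budget $\beta>0$. A *candidate* is a vector $q\in\mathbb Q_{\ge0}^E$ such that $q_e=0$ whenever $w_e>\beta$, and $\sum_ew_eq_e\le2\beta$. Here $\infty\cdot0=0$.

**Proposition 10.** There are $\Gamma=O(\alpha\log^3N)$ and a randomized procedure that, given a candidate $q$, returns one of the following:

1. a deletion set of weight at most $\Gamma\beta$;
2. a linear inequality that is violated by $q$ and satisfied by every vector $q'$ with $q'\ge\mathbf 1_D$ for some deletion set $D$.

Its expected time is $N^{O(k)}$ times a polynomial in the encoding length of the instance, $\beta$ and $q$.

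**Proof of Theorem 1 from Proposition 10.** We first test whether $\mathrm{OPT}=0$. If not, for $\beta=1,2,4,\dots$ we run the ellipsoid method [GLS] on the coordinates with $w_e\le\beta$, starting from a ball that contains $[0,2]^E$ in these coordinates.

A query that is not a candidate is cut off by a violated defining inequality. For a candidate we call Proposition 10. We stop if it returns a deletion set, and otherwise use its inequality as the cut.

Suppose $\beta\ge\mathrm{OPT}$, and let $D^*$ be an optimal deletion set. In these coordinates, consider the cube with lower corner $\mathbf 1_{D^*}$ and side $1/M$. Every point in it has weight at most $\beta+|E|\beta/M\le2\beta$, so none of our inequalities cuts off any of its points. By the usual volume bound, we find a deletion set within a polynomial number of iterations.

We allow that many iterations for each $\beta$. The first deletion set found has weight at most $2\Gamma\cdot\mathrm{OPT}$. A shortest-path computation gives the corresponding solution. Finally, $2\Gamma\le N^{6/k}(\log N)^{O(k)}$. ∎

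The rest of this section proves Proposition 10.

### 4.1 The procedure

Give each arc the *length* $\ell_e=\lceil Mq_e\rceil/M$. Length and cost are different quantities, and distances always refer to length. We have
$$\sum_ew_e\ell_e\le3\beta.\tag{9}$$

An arc is *live* until it is either *deleted* or *dropped*. Deleted arcs form the output. Dropped arcs are ignored from then on and are not paid for. A *component* is a strongly connected component of the live graph.

First delete all arcs with $\ell_e>r$. Their weight is at most $3\beta/r$.

We maintain a vector $x$, reduced costs $\bar c_e=c-x_a+x_b$ for $e=(a,b,c)$, and a number $\sigma$. A closed walk has the same cost under $c$ and $\bar c$. There are two invariants.

* **(I1)** Every live arc has $\bar c_e\ge-\sigma$.
* **(I2)** Every negative simple cycle with no deleted arc is entirely live.

Initially $x=0$, and $\sigma$ is the maximum of $1$ and the absolute values of the right-hand sides. Let $t=O(\log N)$ be an odd integer with $0.6^t\le1/(2N)$. While $\sigma\ge1/n$, perform the following *phase*.

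1. Drop all live arcs with $\bar c_e\ge n\sigma$.

2. Using Lemma 11 below, delete arcs until $\operatorname{dist}(u,v)\le r$ for all $u,v$ in the same component. Then drop all live arcs between different components.

3. Put $\tau=\sigma/(26n)$. For each live arc $e=(a,b,c)$, put $\hat c_e=\lceil\bar c_e/\tau\rceil$ and $\hat e=(a,b,\hat c_e)$. Note that $-26n\le\hat c_e\le L$. By linear programming, find a $(2k+2)$-local distribution $X$ with values in $\{0,\dots,L\}$ such that $\varepsilon_{\hat e}(X)\le q_e$ for all live $e$. If none exists, stop and return a separating inequality, as explained below.

4. Write $u\sim v$ if $u=v$, or if some live closed walk through both has at most $2n$ arcs, length at most $2r$, and cost at most $\tau$. A vertex $v$ in a component $C$ is *heavy* if $v\sim u$ for more than $|C|/2$ vertices $u$. Otherwise it is *light*. Choose a center $u_C$ in each component, taking a heavy vertex if there is one.

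5. Draw independent samples $y^1,\dots,y^t$ from Theorem 4 applied to $X$. For $v\in C$, put
$$z_v=\operatorname{median}_i\,(y^i_v-y^i_{u_C}).$$
Call a live arc $e=(a,b,c)$ *bad* if $z_a-z_b>\hat c_e+12n$. Repeat the sampling until no bad arc has two heavy ends. Then delete all bad arcs.

6. Replace $x$ by $x+\tau z$ and $\sigma$ by $\sigma/2$.

Lengths are multiples of $1/M$. The relation $\sim$ can therefore be computed in polynomial time, by dynamic programming over the number of arcs and the length. The number of phases is polynomial in the input length.

**Correctness.** By (I1), a live simple cycle through an arc dropped in step 1 has positive cost. An arc dropped in step 2 lies on no live cycle. Thus (I2) is preserved.

An arc that survives step 5 has new reduced cost at least
$$\bar c_e-\tau(\hat c_e+12n)\ge-13n\tau=-\sigma/2.$$
Thus (I1) is preserved.

At termination, every live simple cycle has cost greater than $-1$. Its cost is an integer and hence nonnegative. By (I2), the deleted arcs form a deletion set.

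Now suppose the LP in step 3 is infeasible. Let $D$ be any deletion set. Since $\hat c\ge\bar c/\tau$, the live arcs outside $D$ contain no negative cycle under $\hat c$. Since $\hat c\ge-26n$, shortest paths give an integer solution of their rounded constraints in $[-L,0]^V$. Translate it into $[0,L]^V$.

The point mass on this solution shows that the LP is feasible whenever $q$ is replaced by a vector $q'\ge\mathbf 1_D$. The vector $q$ occurs only in the right-hand side of the LP. Farkas' lemma therefore supplies the inequality required in Proposition 10.

### 4.2 The deleted weight

**Lemma 11.** Step 2 can be implemented in polynomial time so that it deletes weight $O(\beta\log^2n/r)$ over all phases together.

**Proof.** Give each vertex the mass
$$\mu(v)=\beta/n+\sum_{e\text{ incident with }v}w_e\ell_e.$$
By (9), $\mu(V)\le7\beta$.

Suppose a component $C$ contains $u,v$ with $\operatorname{dist}(u,v)>r$. Within $C$, the out-ball of radius $r/2$ around $u$ and the in-ball of radius $r/2$ around $v$ are disjoint. One of them has at most $|C|/2$ vertices. Assume it is the out-ball; the other case is symmetric.

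For $0\le s\le r/2$, let $Z_s$ be the out-ball of radius $s$ in $C$. Let $\partial Z_s$ be the set of live arcs from $Z_s$ to $C\setminus Z_s$. An arc of length zero never belongs to it. Put
$$f(s)=\beta/n+\int_0^sw(\partial Z_\theta)\,d\theta.$$
An arc $e$ belongs to $\partial Z_\theta$ for a set of $\theta$ of measure at most $\ell_e$. Thus $f(s)\le\mu(Z_s)\le7\beta$, and
$$\int_0^{r/2}\frac{f'(s)}{f(s)}\,ds\le\ln(7n).$$
So one of the at most $n$ distinct balls satisfies
$$w(\partial Z_s)\le\frac{2\ln(7n)}r\,\mu(Z_s).$$

Delete $\partial Z_s$ and charge its weight to the vertices of $Z_s$ in proportion to $\mu$. The component of each charged vertex shrinks by a factor of at least two. Components never grow, so each vertex is charged at most $\log n$ times in the whole procedure. ∎

**Lemma 12.** Each attempt in step 5 succeeds with probability at least $1/2$.

**Proof.** By Theorem 4, a sample violates $\hat e$ with probability at most $\alpha\ell_e$.

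Consider a live arc $e=(a,b,c)$ whose ends are heavy vertices of a component $C$. The center $u=u_C$ is then heavy. Two subsets of $C$ of size greater than $|C|/2$ intersect, so there are $a',b'$ with
$$a\sim a'\sim u,\qquad b\sim b'\sim u.$$
Fix the at most four closed walks witnessing these relations. Together with $e$, they have total length at most $9r$. Call a sample *good* if it satisfies the rounded constraints of all these arcs. A sample fails to be good with probability at most $9\alpha r=0.09$.

A closed walk witnessing $v\sim v'$ has $\hat c$-cost at most $1+2n\le3n$. Split it at $v$ and $v'$. The two parts give an upper and a lower bound on $y_v-y_{v'}$, valid for every good sample, and these bounds differ by at most $3n$. Hence there are intervals $I_a,I_b$ of length $6n$ that contain $y_a-y_u$ and $y_b-y_u$, respectively, for every good sample.

If more than half the samples are good, then $z_a\in I_a$ and $z_b\in I_b$. Comparing with any one good sample $y$ gives
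$$z_a-z_b\le y_a-y_b+12n\le\hat c_e+12n.$$
So $e$ is bad with probability at most $2^t(0.09)^{t/2}=0.6^t\le1/(2N)$. A union bound over arcs completes the proof. ∎

**Lemma 13.** In every execution, each vertex is light in $O(\log^2n)$ phases.

**Proof.** Let $g=\lceil\log(52n^3)\rceil$. Suppose $v$ is light in a component $C$ during a phase with parameters $\sigma,\tau$. Consider its component $C'$ after step 2, exactly $g$ phases later, if the procedure runs that long.

For $u\in C'\setminus\{v\}$, shortest paths from $u$ to $v$ and back form a closed walk with at most $2n$ arcs and length at most $2r$. By step 1 of the later phase, its cost is at most
$$2n\cdot n\sigma2^{-g}\le\tau.$$
All its arcs were live in the earlier phase, and its cost has not changed. Thus $u\sim v$ held in the earlier phase. Since $v$ was light, $|C'|\le|C|/2$.

So the component of $v$ halves within $g$ phases of any phase in which $v$ is light. A vertex in a singleton component is heavy. Hence $v$ is light in at most $g\log n$ phases. ∎

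**Proof of Proposition 10.** In step 5, both ends of a live arc have the same center. If all $t$ samples satisfy $\hat e$, then so does $z$.

Condition on the history before step 5. By Lemma 12, conditioning on a successful attempt at most doubles probabilities. Thus $e$ is deleted in this step with probability at most $2t\alpha\ell_e$. If both its ends are heavy, it is not deleted.

By Lemma 13, the probability that step 5 ever deletes $e$ is therefore $O(\alpha\ell_e\log^3N)$. In particular, arcs of length zero, which include all hard arcs, are never deleted in any step.

Combine this with (9), Lemma 11 and the initial deletion. The expected weight deleted before the procedure finishes or stops is at most $\Gamma\beta/2$, for some $\Gamma=O(\alpha\log^3N)$. If a run finishes with weight greater than $\Gamma\beta$, repeat it. By Markov's inequality, this happens with probability at most $1/2$. ∎

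This completes the proof of Theorem 1.

## 5. The ratio $d/2$ is optimal at fixed depth

Notation in this section is independent of Sections 3 and 4.

### 5.1 Two known tools

A unique game consists of a bipartite multigraph on $U\cup W$ and a permutation $\pi_{uw}$ of $[R]$ for each edge. A labeling $\ell$ satisfies the edge $uw$ if $\ell(w)=\pi_{uw}(\ell(u))$. We use the following consequence of the UGC, due to Khot and Regev [KR].

> For every $\eta>0$ there is $R$ such that the following cases are NP-hard to distinguish, even when all vertices of $W$ have the same degree.
>
> **Yes:** Some labeling satisfies every edge incident with a set $W'\subseteq W$ of size at least $(1-\eta)|W|$.
>
> **No:** Every labeling satisfies at most an $\eta$ fraction of the edges.

For a function $f$ on a product probability space, with Efron–Stein decomposition $f=\sum_If_I$, define
$$\operatorname{Inf}^{\le D}_r(f)=\sum_{I\ni r,\ |I|\le D}\|f_I\|_2^2.$$
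This is convex in $f$. If $f$ takes values in $[0,1]$, each such influence is at most $1$, and their sum is at most $D$.

The second tool is due to Mossel [Mos, Lemma 2.9, Theorem 6.3 and Lemma 6.6]; see also [Lee, Sections 2 and 3].

> Fix a distribution on a finite set $\Omega_1\times\Omega_2$ whose support is a connected bipartite graph, and fix $\gamma>0$. There are $D$ and $\tau>0$ such that the following holds for every $R$. Suppose $f:\Omega_1^R\to[0,1]$ and $h:\Omega_2^R\to[0,1]$ have means at least $\gamma$, and $\min\{\operatorname{Inf}^{\le D}_r(f),\operatorname{Inf}^{\le D}_r(h)\}\le\tau$ for all $r$. Then $\mathbb E[f(x)h(s)]>0$, where the pairs $(x_r,s_r)$ are drawn independently from the given distribution.

### 5.2 The reduction

Fix $d\ge2$ and a large even integer $q$. Put $T=dq/2$ and $H=dq$. Choose a small rational $\gamma>0$ with $2d(T+q)\gamma\le1$.

Let $\Omega=\{0,\dots,T-1\}\cup\{*\}$. Give it the measure $\nu$ with $\nu(*)=\gamma$ and equal mass on the other elements. Say that $x\in\Omega^R$ *covers* $s\in\mathbb Z_T^R$ if $x_r\in\{s_r,*\}$ for all $r$.

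Apply Mossel's theorem to the following distribution. The value $s$ is uniform in $\mathbb Z_T$, and $x$ equals $*$ with probability $\gamma$ and $s$ otherwise. Its support graph is connected through $*$. We obtain $D$ and $\tau$ with this property:

> **(C)** If $f:\Omega^R\to[0,1]$ has mean at least $\gamma$ and $\operatorname{Inf}^{\le D}_r(f)\le\tau$ for all $r$, then the points with $f(x)>0$ together cover more than a $1-\gamma$ fraction of $\mathbb Z_T^R$.

Indeed, otherwise the indicator $h$ of the uncovered set would have mean at least $\gamma$, while $\mathbb E[f(x)h(s)]=0$.

Take a unique game with
$$\eta<\min\Bigl\{\gamma,\ \frac{\gamma\tau^2}{4d(q+1)D}\Bigr\}.$$
Put $\kappa_0=T$ and $\kappa_1=\dots=\kappa_q=1$. The TCT instance is as follows.

* There is a job $(i,j,w,x)$ for every $i\in[d]$, $j\in\{0,\dots,q\}$, $w\in W$ and $x\in\Omega^R$.
* This job is either *slow*, with duration $H+j$ and cost zero, or *fast*, with duration zero and cost $\kappa_j\nu^{\otimes R}(x)/|W|$.
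* There is an arc from $(i,j,w,x)$ to $(i+1,j',w',x')$ if $w$ and $w'$ have a common neighbor $u$ with the following property. For every $r\in[R]$, either
$$x'_{\pi_{uw'}(r)}\equiv x_{\pi_{uw}(r)}+j\pmod T,$$
or one of these two entries is $*$. The partial order is the transitive closure of these arcs.
* The deadline is $dH+T-1$.

The instance has polynomial size and depth $d$.

A chain with at most $d-1$ slow jobs has duration at most $(d-1)(H+q)\le dH$, so it meets the deadline. A chain of $d$ jobs has one job in each layer $i$, and its consecutive jobs are joined by arcs. Therefore a solution is feasible exactly when every chain of $d$ slow jobs satisfies
$$j_1+\dots+j_d\le T-1.\tag{10}$$

### 5.3 The Yes case

Make $(i,j,w,x)$ slow exactly when
$$w\in W',\qquad x_{\ell(w)}\ne*,\qquad x_{\ell(w)}+j\le T-1.$$
Along an arc between slow jobs, the entry $x_{\ell(w)}$ increases by exactly $j$ as an integer. Summing along a chain, and using the last condition for the final job, gives (10).

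For fixed $i,j$, the fast jobs have measure at most $\eta+\gamma+j/T$. The total cost is thus at most
$$d(T+q)(\eta+\gamma)+d\sum_{j=1}^q\frac jT\le1+(q+1)=q+2.$$

### 5.4 The No case

Fix a feasible solution. Let $g_{w,i,j}(x)$ indicate that the job $(i,j,w,x)$ is slow. Averaging over the edges at $u\in U$, define
$$f_{u,i,j}(x)=\mathbb E_{w\sim u}\,g_{w,i,j}(x\circ\pi_{uw}^{-1}).$$
Choose $u$ with probability proportional to its degree. The vertices of $W$ have equal degree, so the cost of the solution is $\mathbb E_u\,C(u)$, where
$$C(u)=\sum_{i,j}\kappa_j\,(1-\mathbb Ef_{u,i,j}).$$

Call $u$ *influential* if $\operatorname{Inf}^{\le D}_r(f_{u,i,j})>\tau$ for some $i,j,r$.

**Influential vertices have measure at most $\gamma$.** Label each influential $u$ with such an $r$. By convexity, at least a $\tau/2$ fraction of the edges $uw$ at $u$ satisfy
$$\operatorname{Inf}^{\le D}_{\pi_{uw}(r)}(g_{w,i,j})\ge\tau/2.$$
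For each $w$, list all coordinates with degree-$D$ influence at least $\tau/2$ in some $g_{w,i,j}$. The list has at most $2d(q+1)D/\tau$ elements. Label $w$ uniformly from its list, and assign all remaining labels arbitrarily.

If the influential vertices had measure greater than $\gamma$, the expected fraction of satisfied edges would be at least $\gamma\tau^2/(4d(q+1)D)>\eta$. This contradicts the No case.

**Every other vertex has $C(u)\ge(1-\gamma)T$.** If $\mathbb Ef_{u,i,0}<\gamma$ for some $i$, this follows from $\kappa_0=T$. Otherwise, let $j_i$ be the largest $j$ with $\mathbb Ef_{u,i,j}\ge\gamma$.

Since $d\gamma\le1$, property (C) and a union bound give an $s\in\mathbb Z_T^R$ with the following property. For every $i$, the point
$$s+(j_1+\dots+j_{i-1})\mathbf 1$$
is covered by some $x^i$ with $f_{u,i,j_i}(x^i)>0$.

For each $i$, choose a neighbor $w_i$ of $u$ such that the job $(i,j_i,w_i,x^i\circ\pi_{uw_i}^{-1})$ is slow. These $d$ jobs form a chain, with $u$ witnessing every arc. By (10), $\sum_ij_i<T$. The maximality of the $j_i$ now gives
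$$C(u)\ge(1-\gamma)\sum_i(q-j_i)\ge(1-\gamma)(dq-T)=(1-\gamma)T.$$

Every feasible solution therefore costs at least $(1-\gamma)^2T$. The ratio between the No and Yes cases is at least
$$(1-\gamma)^2\cdot\frac d2\cdot\frac q{q+2}.$$
This exceeds $d/2-\epsilon$ for large $q$ and small $\gamma$, proving Theorem 3. ∎

## 6. Open questions

The subpolynomial ratio in Corollary 2 uses quasi-polynomial time. It remains open whether a ratio $N^{o(1)}$ is achievable in polynomial time, and whether a polylogarithmic ratio is achievable in quasi-polynomial time.

## References

[ABSS] S. Arora, L. Babai, J. Stern, Z. Sweedyk. The hardness of approximate optima in lattices, codes, and systems of linear equations. *J. Comput. Syst. Sci.* 54, 1997.

[AK] E. Amaldi, V. Kann. On the approximability of minimizing nonzero variables or unsatisfied relations in linear systems. *Theoret. Comput. Sci.* 209, 1998.

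[Arı] E. Arıkan. Channel polarization. *IEEE Trans. Inf. Theory* 55, 2009.

[B+] G. Baier, T. Erlebach, A. Hall, E. Köhler, P. Kolman, O. Pangrác, H. Schilling, M. Skutella. Length-bounded cuts and flows. *ACM Trans. Algorithms* 7, 2010.

[BGMM] K. Bérczi, A. Göke, L. M. Mendoza-Cadena, M. Mnich. Resolving infeasibility of linear systems: a parameterized approach. arXiv:2209.02017.

[BNW] A. Bernstein, D. Nanongkai, C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. *FOCS*, 2022.

[CFLP] R. Carr, L. Fleischer, V. Leung, C. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. *SODA*, 2000.

[ChK] J. Chuzhoy, S. Khanna. Polynomial flow-cut gaps and hardness of directed cut problems. *J. ACM* 56, 2009.

[CK] E. Chlamtáč, P. Kolman. How to cut a ball without separating: improved approximations for length bounded cut. *APPROX*, 2020.

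[DHV] S. Daboul, S. Held, J. Vygen. Approximating the discrete time-cost tradeoff problem with bounded depth. arXiv:2011.02446.

[ENSS] G. Even, J. Naor, B. Schieber, M. Sudan. Approximating minimum feedback sets and multicuts in directed graphs. *Algorithmica* 20, 1998.

[GLS] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.

[Gol] A. V. Goldberg. Scaling algorithms for the shortest paths problem. *SIAM J. Comput.* 24, 1995.

[KR] S. Khot, O. Regev. Vertex cover might be hard to approximate to within $2-\varepsilon$. *J. Comput. Syst. Sci.* 74, 2008.

[Lee] E. Lee. Improved hardness for cut, interdiction, and firefighter problems. arXiv:1607.05133.

[LR] T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. *J. ACM* 46, 1999.

[Mos] E. Mossel. Gaussian bounds for noise correlation of functions. *Geom. Funct. Anal.* 19, 2010.

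[MPX] G. L. Miller, R. Peng, S. C. Xu. Parallel graph decompositions using random shifts. *SPAA*, 2013.

[OAI] OpenAI. The Unique Games Theorem. Preprint, September 2026, github.com/openai/math.

[SA] H. D. Sherali, W. P. Adams. A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems. *SIAM J. Discrete Math.* 3, 1990.

[Sku] M. Skutella. Approximation algorithms for the discrete time-cost tradeoff problem. *Math. Oper. Res.* 23, 1998.

[Sve] O. Svensson. Hardness of vertex deletion and project scheduling. *Theory of Computing* 9, 2013.
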